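\documentclass[11pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,mathtools}
\usepackage{enumitem}

\title[Kazhdan groups with exponentially many maximal subgroups]{Kazhdan groups with exponentially many maximal subgroups and with linear growth of mod $p$ homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bbf}{\mathbb F}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\bbe}{\mathbb E}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}


\begin{abstract}
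We show that property (T) does not force subexponential subgroup growth. For every $C>1$ we construct a finitely presented Kazhdan group that has at least $C^n$ maximal subgroups of index at most $n$ for all large $n$, and that maps onto $\Alt(n)^{\lceil C^n\rceil}$ for infinitely many $n$. For every prime $p$ we also construct a finitely presented Kazhdan group with a chain of normal subgroups of $p$-power index along which the first mod $p$ homology grows linearly in the index. In particular, this chain has positive rank gradient. The main step is to replace the lamp group of a wreath product, which obstructs property (T), by the dual of an expander code. The alternating quotients then come from the angle criterion for property (T) and an estimate for three commuting unitary representations.
\end{abstract}
\maketitle

\section{Introduction}

A countable group $G$ has \emph{property (T)}, or is a \emph{Kazhdan group}, if every unitary representation of $G$ with almost invariant vectors has a nonzero invariant vector. Kazhdan groups are finitely generated, and the property passes to quotients and to subgroups of finite index. Thus no finite index subgroup of a Kazhdan group maps onto $\bbz$.

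We will measure the supply of finite index subgroups of a finitely generated group $G$ by the following quantities.
\begin{itemize}[leftmargin=*]
\item The \emph{subgroup growth} $s_n(G)$ is the number of subgroups of index at most $n$. The \emph{maximal subgroup growth} $m_n(G)$ counts those which are maximal.
\item For a subgroup $H$ of finite index, $\rk(H)$ is the least size of a generating set of $H$. The \emph{rank gradient} of a descending chain $(G_i)$ of finite index subgroups is $\lim_i(\rk(G_i)-1)/[G:G_i]$.
\item For a prime $p$, we write $b_p(H)\coloneqq\dim\Hom(H,\bbf_p)=\dim H_1(H;\bbf_p)$.
\end{itemize}
Schreier's formula gives
\begin{equation}\label{schreier}
b_p(H)\le \rk(H)\le \rk(G)\,[G:H].
\end{equation}
The familiar source of groups with at least exponential subgroup growth, or with linear growth in \eqref{schreier}, is a finite index subgroup that maps onto a nonabelian free group. Such groups are called \emph{large}. We show that both phenomena also occur among Kazhdan groups.

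\begin{theorem}\label{mainthm}
There are integers $n_1<n_2<\cdots$ with $\sup_r n_{r+1}/n_r<\infty$ such that the following holds. For every $C>1$ there is a Kazhdan group $G$ that maps onto $\Alt(n_r)^{\lceil C^{n_r}\rceil}$ for every $r$ and satisfies
\[
s_n(G)\ge m_n(G)\ge C^n\quad\text{for all } n\ge n_1.
\]
The group $G$ can be taken to be torsion-free and hyperbolic, and hence finitely presented.
\end{theorem}

The number of generators in our construction grows with $C$, and the numerical constants are far from the best possible. The proof rests on the following result, which applies to every Kazhdan group.

\begin{theorem}\label{extension}
Let $\Gamma$ be a Kazhdan group, $p$ a prime and $C>0$. There is a finitely generated $\bbf_p\Gamma$-module $M$ such that $M\rtimes\Gamma$ is a Kazhdan group and
\[
b_p(M\rtimes\Lambda)\ge C\,[\Gamma:\Lambda]\quad\text{for every subgroup $\Lambda\le\Gamma$ of finite index.}
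\]
\end{theorem}

\begin{corollary}\label{gradient}
For every prime $p$ there are a torsion-free hyperbolic Kazhdan group $G$ and normal subgroups $G=G_0>G_1>\cdots$ with $[G:G_i]=p^i$ and $b_p(G_i)\ge p^i$. In particular, the chain $(G_i)$ has positive rank gradient, and $G$ has at least $p^{p^i-1}$ subnormal subgroups of index $p^{i+1}$.
\end{corollary}

To deduce the corollary, let $\Gamma$ be the kernel of $\SL_3(\bbz)\to\SL_3(\bbz/p)$. Its quotients by the congruence subgroups of level $p^j$ are finite $p$-groups of unbounded order, so it has a chain of normal subgroups $\Lambda_i$ of index $p^i$. Apply Theorem \ref{extension} with $C=1$, and pull the subgroups $M\rtimes\Lambda_i$ back to the hyperbolic cover given by Theorem \ref{cover} below. The subnormal subgroups are the kernels of the nonzero homomorphisms $G_i\to\bbf_p$.

Corollary \ref{gradient} is optimal up to constants in three respects. The growth of $b_p$ and of the rank matches \eqref{schreier}. The abelianization of $G_i$ has order exponential in the index, which matches the upper bound of Lubotzky and Weiss \cite{LW} for Kazhdan groups. Finally, the subnormal subgroup growth of any finitely generated group is at most exponential \cite[Chapter 2]{LS}.

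We turn to earlier work. The classical Kazhdan groups have few subgroups: for $\SL_3(\bbz)$, the quantity $\log s_n$ has order $(\log n)^2/\log\log n$, see \cite{LS}. Much faster growth became available with Ershov's Golod--Shafarevich groups with property (T) \cite{Ers08}. Jaikin-Zapirain's appendix to \cite{Ers11} gives Kazhdan groups with $s_n\ge\exp(n^\beta)$ for some $\beta>0$ and infinitely many $n$. As for maximal subgroups, Kassabov \cite{Kas} made the alternating groups into expanders, Caprace and Kassabov \cite{CK} constructed Kazhdan groups of polynomial automorphisms with infinitely many alternating quotients, and Bartholdi and Kassabov \cite{BK} obtained large powers of alternating groups as quotients of a Kazhdan group. To our knowledge, all previous lower bounds are subexponential, and the following question was open.

\begin{question}[Subgroup growth of Kazhdan groups]\label{q-growth}
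Does every Kazhdan group $G$ satisfy $\log s_n(G)=o(n)$? Does it at least satisfy $\log m_n(G)=o(n)$?
\end{question}

A related question concerns the rank gradient, introduced by Lackenby \cite{Lac05}. The known results for Kazhdan groups point towards vanishing. Sublinear growth of the rank holds for wide classes of higher rank lattices \cite{AGN,FMW}. Hutchcroft and Pete \cite{HP} proved that infinite Kazhdan groups have cost one, and cost is the measurable counterpart of the rank gradient \cite{AN}. Lackenby \cite{Lac09} studied finitely presented groups with a chain as in Corollary \ref{gradient} along which $b_p$ grows linearly. He proved that either the group is large, or it has property $(\tau)$ with respect to the chain.

\begin{question}[Rank and homology growth]\label{q-gradient}
Is the rank gradient of a Kazhdan group zero along every strictly descending chain of finite index normal subgroups? Is a finitely presented group large whenever $b_p$ grows linearly along such a chain?
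\end{question}

Theorem \ref{mainthm} and Corollary \ref{gradient} answer all parts of Questions \ref{q-growth} and \ref{q-gradient} in the negative. We stress that our chains have nontrivial intersection, so we do not settle the version of Question \ref{q-gradient} in which $\bigcap_iG_i$ is required to be trivial. Nor do we know whether exponential growth is the limit in Theorem \ref{mainthm}.

\begin{question}\label{q-super}
Is there a Kazhdan group $G$ with $\limsup_n n^{-1}\log s_n(G)=\infty$?
\end{question}

We now describe the proofs and the origin of their ingredients.

Linear growth of $b_p$ is easy to obtain without property (T). Take $M=(\bbf_p\Gamma)^d$, so that $M\rtimes\Gamma$ is a wreath product. Every function $\Gamma/\Lambda\to\bbf_p^d$ then gives a homomorphism $M\rtimes\Lambda\to\bbf_p$. When $\Gamma$ is infinite, this group is not Kazhdan. The reason is that the dual $\widehat M=(\bbf_p^d)^\Gamma$ carries invariant probability measures that give no mass to $0$ and yet are arb\-i\-trarily close to the point mass at $0$, for instance Bernoulli measures of small density.

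We remove these measures by imposing local linear constraints. View a point of $\widehat M$ as a labelling of the edges of a $d$-regular bipartite Cayley graph of $\Gamma$, and require the labels around each vertex to form a word of a fixed linear code. This is the construction of Tanner \cite{Tan} and of Sipser and Spielman \cite{SS}, carried out on an infinite graph. The constraints cost at most half of the dimensions, so linear growth survives. The usual proof that an expander code has linear distance uses only a spectral gap, and property (T) of $\Gamma$ supplies that gap in every ergodic action. Hence every ergodic random nonzero codeword has density bounded below. The spectral measure method (see \cite{Bur,CT}) converts this into property (T) for $M\rtimes\Gamma$. The closest precedents for this step are the works of Alon, Lubotzky and Wigderson \cite{ALW} and of Meshulam and Wigderson \cite{MW}, who built expanders from finite semidirect products with codes in group algebras. Lackenby \cite{Lac09} went in the opposite direction, from homology growth to good codes.

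The group $H_1=M\rtimes\Gamma$ has exponentially many actions on $X\times\bbf_p$, where $X$ is a finite $\Gamma$-set, but they are imprimitive. To make them primitive we act on triples $(x,y,z)\in X\times\bbf_p\times\bbf_p$ by three groups. The group $H_1$ changes $y$ according to $x$, a cyclic group $H_2$ changes $z$ according to $y$, and $H_3=\Gamma^{\bbf_p}$ changes $x$ according to $z$. This cyclic pattern follows \cite{CK}, and letting a group act independently on parallel slices follows \cite{Kas}. Each pair of these groups generates a group of simple structure, and the criterion of Dymara and Januszkiewicz \cite{DJ}, in the form due to Ershov and Jaikin-Zapirain \cite{EJ}, only asks about pairs. The hardest pair is $H_2,H_3$. For it we use a version, for infinite groups, of the principle known in quantum information as monogamy of entanglement \cite{CKW}.

Section \ref{sec:prelim} collects the background. Theorem \ref{extension} is proved in Section \ref{sec:codes}. Section \ref{sec:three} contains the estimate for three commuting representations, and Section \ref{sec:angles} bounds the three angles. In Section \ref{sec:construction} we define the group and prove Theorem \ref{mainthm}.

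\section{Preliminaries}\label{sec:prelim}

\subsection{Order of the parameters}\label{sec:parameters}

The parameters are fixed one after another.
\begin{itemize}[leftmargin=*]
\item We put $\delta=1/50$ and $\lambda=1/100$. These are the relative distance of the local code and the bound on the averaging operator.
\item Next come the prime $p$ and the Kazhdan group $\Gamma$. They are arbitrary in Section \ref{sec:codes}. In Sections \ref{sec:three}--\ref{sec:construction} we take $p=5$ and $\Gamma=\SL_3(\bbf_\ell[t])$, where $\ell$ is a fixed prime with $D\coloneqq\ell-1\ge 20^4$.
\item Last comes the length $d$ of the local code, which is large in terms of $C$.
\end{itemize}

\subsection{Kazhdan groups and averaging}\label{sec:averaging}

Our general reference is \cite{BHV}. All representations are unitary, and $V^H$ denotes the space of $H$-fixed vectors in $V$.

Let $\Gamma$ be a Kazhdan group. Fix a symmetric probability measure $\mu$ on $\Gamma$ with rational weights, finite generating support and $\mu(e)\ge\frac12$. For every representation $\rho$, the operator $\rho(\mu)=\sum_g\mu(g)\rho(g)$ is a positive contraction, and
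\[
\langle(1-\rho(\mu))\xi,\xi\rangle=\frac12\sum_g\mu(g)\|\rho(g)\xi-\xi\|^2.
\]
By property (T) there is $\kappa>0$, independent of $\rho$, such that $\|\rho(\mu)\|\le1-\kappa$ on the orthogonal complement of the fixed vectors. We use this in three ways.
\begin{enumerate}[leftmargin=*]
\item An almost invariant vector is close to an invariant one.
\item Let $\bbe_j$ denote the average with respect to $\mu^{*j}$. Then $\bbe_j\,\rho(g)$ converges in norm to the projection onto the fixed vectors.
\item There are arbitrarily large multiples $d$ of $4$, and lists $s_1,\dots,s_d\in\Gamma$ with repetitions allowed, such that
\begin{equation}\label{gap}
\Big\|\frac1d\sum_{i=1}^d\rho(s_i)\Big\|\le\lambda\quad\text{whenever $\rho$ has no nonzero fixed vector.}
\end{equation}
Indeed, choose $j$ with $(1-\kappa)^j\le\lambda$, and take a list whose empirical distribution is $\mu^{*j}$.
\end{enumerate}

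The following theorem combines results of Shalom \cite{Sha} and of Ollivier and Wise \cite{OW}. The combination was noted by Cornulier \cite{Cor}.

\begin{theorem}\label{cover}
Every Kazhdan group is a quotient of a torsion-free hyperbolic Kazhdan group.
\end{theorem}

\subsection{Spectral measures}\label{sec:spectral}

Let $N$ be a countable $\bbf_p$-vector space, and let $\widehat N=\Hom(N,\bbf_p)$ be its compact metrizable dual. A unit vector $\xi$ in a representation $(\rho,V)$ of $N$ determines a probability measure $\nu$ on $\widehat N$ by
\[
\langle\rho(m)\xi,\xi\rangle=\int e^{2\pi i\chi(m)/p}\,d\nu(\chi),\quad m\in N.
\]
Since $|e^{2\pi ij/p}-1|\ge4/p$ for $j\not\equiv0$ modulo $p$, we have
\begin{equation}\label{displacement}
\nu\{\chi:\chi(m)\ne0\}\le\frac{p^2}{16}\|\rho(m)\xi-\xi\|^2.
\end{equation}
For a subspace $N'\le N$, the $\nu$-measure of the annihilator of $N'$ is the squared norm of the projection of $\xi$ onto $V^{N'}$.

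Suppose that $\rho$ extends to a semidirect product $N\rtimes K$ and that $K$ fixes $\xi$. Then $\nu$ is invariant under the dual action $(k\chi)(m)=\chi(k^{-1}m)$. Moreover, the projection of $\xi$ onto $V^N$ is fixed by $N\rtimes K$. Thus $\nu(\{0\})>0$ implies $V^{N\rtimes K}\ne0$.

\subsection{Angles between subgroups}

Two subgroups $H,K$ of a group are \emph{$\varepsilon$-orthogonal} if
\[
|\langle v,v'\rangle|\le\varepsilon\|v\|\|v'\|,\quad v\in V^H,\ v'\in V^K,
\]
for every representation $V$ of $\langle H,K\rangle$ with no nonzero fixed vector. This property passes to the images of $H$ and $K$ under any homomorphism defined on $\langle H,K\rangle$. We need the following case of \cite[Theorem 1.2]{EJ}.

\begin{theorem}[angle criterion]\label{criterion}
Suppose that $G$ is generated by three subgroups which have property (T) and are pairwise $\varepsilon$-orthogonal for some $\varepsilon<\frac12$. Then $G$ has property (T).
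\end{theorem}

\subsection{Linear codes}\label{sec:GV}

Let $d$ be a multiple of $4$. There is a $\frac d4\times d$ matrix $(h_{ji})$ over $\bbf_p$ such that
\begin{equation}\label{distance}
\text{every nonzero vector in the kernel of $(h_{ji})$ has at least $\delta d$ nonzero entries.}
\end{equation}
This is the Gilbert--Varshamov argument. The binary entropy of $\delta$ is less than $0.15$, so there are at most $2^{0.15d}p^{\delta d}\le p^{0.17d}$ vectors with fewer than $\delta d$ nonzero entries. A uniformly random matrix annihilates a given nonzero vector with probability $p^{-d/4}$, and a union bound applies.

\subsection{The base group and its actions}\label{sec:base}

The group $\Gamma=\SL_3(\bbf_\ell[t])$ is a lattice in $\SL_3(\bbf_\ell((1/t)))$, so it has property (T).

\begin{lemma}\label{quasirandom}
Every nontrivial representation of $\Gamma=\SL_3(\bbf_\ell[t])$ has dimension at least $D=\ell-1$. Consequently $\Gamma$ is perfect, and every orbit of $\Gamma$ that is not a single point has at least $D$ points.
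\end{lemma}
\begin{proof}
Since $\bbf_\ell[t]$ is a Euclidean ring, $\Gamma$ is generated by elementary matrices. One of them, say $g$, acts nontrivially. It has order $\ell$, and diagonal matrices conjugate it to each of $g^2,\dots,g^{\ell-1}$. Hence all $\ell-1$ primitive $\ell$-th roots of unity are eigenvalues of $g$. The last two claims follow by considering one-dimensional representations and permutation representations.
\end{proof}

For $r\ge1$, let $X_r$ be the set of points of the projective plane over $\bbf_{\ell^r}$. Fix a surjective ring homomorphism $\bbf_\ell[t]\to\bbf_{\ell^r}$. It induces a surjection $\Gamma\to\SL_3(\bbf_{\ell^r})$, and therefore a $2$-transitive action of $\Gamma$ on $X_r$. We set
\begin{equation}\label{nr}
n_r\coloneqq25\,|X_r|=25(\ell^{2r}+\ell^r+1),\qquad\text{so that}\quad n_{r+1}\le\ell^2n_r.
\end{equation}

We will recognize alternating groups by the following classical theorem; see \cite[\S13]{Wie}.

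\begin{theorem}[Marggraf]\label{marggraf}
Let a primitive permutation group of degree $n$ contain a subgroup that is transitive on a set of $k$ points and fixes all the other points. If $2\le k<n/2$, then the group contains $\Alt(n)$.
\end{theorem}

\section{Kazhdan extensions from expander codes}\label{sec:codes}

In this section $\Gamma$ is any Kazhdan group and $p$ is any prime. Take $d$ and $s_1,\dots,s_d$ as in \eqref{gap}, and $(h_{ji})$ as in \eqref{distance}. Let $M$ be the $\bbf_p\Gamma$-module with generators $e_1,\dots,e_d$ and relations
\begin{equation}\label{relations}
\sum_{i=1}^dh_{ji}\,e_i=0,\qquad\sum_{i=1}^dh_{ji}\,s_ie_i=0,\qquad j=1,\dots,\frac d4.
\end{equation}
For a finite $\Gamma$-set $X$, let $\bbf_p^X$ be the module of functions on $X$, with the action $(\gamma f)(x)=f(\gamma^{-1}x)$. A homomorphism $M\to\bbf_p^X$ is a $d$-tuple of functions satisfying \eqref{relations}. This is a system of $d|X|/2$ homogeneous linear equations in $d|X|$ unknowns. Hence
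\begin{equation}\label{rate}
\dim\Hom_\Gamma(M,\bbf_p^X)\ge\frac d2|X|.
\end{equation}

The second property of $M$ concerns invariant measures on its dual. Put
\[
E_i\coloneqq\{\chi\in\widehat M:\chi(e_i)\ne0\},\qquad w(\nu)\coloneqq\frac1d\sum_{i=1}^d\nu(E_i).
\]

\begin{proposition}[invariant random codewords are dense]\label{density}
Every $\Gamma$-invariant Borel probability measure $\nu$ on $\widehat M$ satisfies
\[
w(\nu)\ge\delta(\delta-\lambda)\,\nu(\widehat M\setminus\{0\})=\frac1{5000}\,\nu(\widehat M\setminus\{0\}).
\]
\end{proposition}
\begin{proof}
By the ergodic decomposition we may assume that $\nu$ is ergodic. If $w(\nu)=0$, then by invariance almost every $\chi$ vanishes on all the elements $\gamma e_i$. In that case $\nu$ is the point mass at $0$, and the claim holds. We may therefore assume that $w\coloneqq w(\nu)>0$.

Note that $s_iE_i=\{\chi:\chi(s_ie_i)\ne0\}$. Define
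\[
A\coloneqq\bigcup_{i=1}^dE_i,\qquad B\coloneqq\bigcup_{i=1}^ds_iE_i.
\]
By \eqref{relations}, both $(\chi(e_i))_i$ and $(\chi(s_ie_i))_i$ lie in the kernel of $(h_{ji})$. So \eqref{distance} gives the pointwise inequalities
\[
\sum_i1_{E_i}\ge\delta d\,1_A,\qquad\sum_i1_{s_iE_i}\ge\delta d\,1_B.
\]
Integrating and using the invariance of $\nu$, we obtain
\begin{equation}\label{AB}
\nu(A)\le w/\delta,\qquad\nu(B)\le w/\delta.
\end{equation}

By ergodicity, the representation of $\Gamma$ on the mean zero functions in $L^2(\nu)$ has no nonzero fixed vector, so \eqref{gap} applies to it. Since $s_iE_i\subset s_iA\cap B$, splitting $1_A$ and $1_B$ into constant and mean zero parts gives
\[
w\le\frac1d\sum_{i=1}^d\nu(s_iA\cap B)\le\nu(A)\nu(B)+\lambda\sqrt{\nu(A)\nu(B)}\overset{\eqref{AB}}{\le}\frac{w^2}{\delta^2}+\frac{\lambda w}\delta.
\]
Dividing by $w$ yields $w\ge\delta(\delta-\lambda)$.
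\end{proof}

\begin{proposition}\label{kazhdan}
The group $M\rtimes\Gamma$ has property (T).
\end{proposition}
\begin{proof}
Let $\rho$ be a representation of $M\rtimes\Gamma$ with almost invariant vectors. Since $\Gamma$ has property (T), there is a unit vector $\xi$ that is fixed by $\Gamma$ and satisfies $\|\rho(e_i)\xi-\xi\|\le1/(100p)$ for $i=1,\dots,d$. Its spectral measure $\nu$ on $\widehat M$ is $\Gamma$-invariant, and $w(\nu)\le1/160000$ by \eqref{displacement}. Proposition \ref{density} gives $\nu(\{0\})\ge31/32$. By subsection \ref{sec:spectral}, $\rho$ has a nonzero fixed vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Take $d\ge2C$. The group $M\rtimes\Gamma$ is Kazhdan by Proposition \ref{kazhdan}. Let $\Lambda\le\Gamma$ have finite index, let $X=\Gamma/\Lambda$, and let $x_0\in X$ be the trivial coset. Each $\varphi\in\Hom_\Gamma(M,\bbf_p^X)$ defines a $\Lambda$-invariant linear functional $m\mapsto\varphi(m)(x_0)$ on $M$. This functional determines $\varphi$, because $\varphi(m)(\gamma x_0)=\varphi(\gamma^{-1}m)(x_0)$. It extends to a homomorphism $M\rtimes\Lambda\to\bbf_p$ that vanishes on $\Lambda$. The bound on $b_p$ now follows from \eqref{rate}.
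\end{proof}

\begin{remark}
The actions of $M\rtimes\Gamma$ that arise from this proof all have blocks of size $p$. The rest of the paper is needed only for the statements about maximal subgroups and alternating quotients.
\end{remark}

\section{Three commuting representations}\label{sec:three}

From now on $\Gamma=\SL_3(\bbf_\ell[t])$. If $\rho$ and $\rho'$ are commuting representations of $\Gamma$ on the same space, we write $\rho\rho'$ for the representation $g\mapsto\rho(g)\rho'(g)$. The goal of this section is the following estimate.

\begin{proposition}\label{monogamy}
Let $\rho_0,\rho_1,\rho_2$ be pairwise commuting representations of $\Gamma$ on a Hilbert space $V$, and suppose that $\rho_0$ has no nonzero fixed vector. If $v$ is fixed by $\rho_0\rho_1$ and $v'$ is fixed by $\rho_0\rho_2$, then
\[
|\langle v,v'\rangle|\le D^{-1/4}\|v\|\|v'\|.
\]
\end{proposition}

For a finite group one could decompose $V$ into tensor products and compute. Here we use the commutativity of the spherical operators for the diagonal subgroup of $\Gamma\times\Gamma$, together with a standard bound on matrix coefficients.

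\begin{lemma}\label{coefficient}
Let $\tau$ be a positive definite function on $\Gamma$ with $\tau(e)=1$. Then $\lim_j\bbe_j\,\tau(g)$ exists and is nonnegative. If this limit is zero, then $\lim_j\bbe_j|\tau(g)|^2$ exists and is at most $1/D$.
\end{lemma}
\begin{proof}
Write $\tau(g)=\langle\sigma(g)\xi,\xi\rangle$, where $\xi$ is a cyclic unit vector. The first limit is the squared norm of the projection of $\xi$ onto the fixed vectors. Suppose that it is zero. Since $\xi$ is cyclic, $\sigma$ then has no nonzero fixed vector.

Let $R$ be the orthogonal projection onto the line through $\xi$. The group acts unitarily on Hilbert--Schmidt operators by conjugation, so $\bbe_j\,\sigma(g)R\sigma(g)^{-1}$ converges in the Hilbert--Schmidt norm to an operator $T$ that commutes with $\sigma$. This operator is positive and has trace at most $1$. Its eigenspaces for nonzero eigenvalues are nontrivial representations of $\Gamma$, so they have dimension at least $D$ by Lemma \ref{quasirandom}. Hence $\|T\|\le1/D$, and $\lim_j\bbe_j|\tau(g)|^2=\langle T\xi,\xi\rangle\le1/D$.
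\end{proof}

\begin{proof}[Proof of Proposition \ref{monogamy}]
We may assume that $v$ and $v'$ are unit vectors. Put $\sigma=\rho_0\rho_2$, and let $Q$ be the projection onto its fixed vectors. For $g\in\Gamma$, consider the operator $Z(g)\coloneqq Q\rho_0(g)Q$ on $QV$. We have
\[
\sigma(k)\rho_0(g)=\rho_0(kgk^{-1})\sigma(k),\qquad\sigma(k)Q=Q\sigma(k)=Q.
\]
It follows that $Z$ is constant on conjugacy classes. Writing $Q=\lim_j\bbe_j\,\sigma(k)$, with the average taken over $k$, we also get
\[
Z(g)Z(h)=\lim_j\bbe_j\,Z(gkhk^{-1})=\lim_j\bbe_j\,Z(hk^{-1}gk)=Z(h)Z(g).
\]
The last step uses the symmetry of $\mu$. Since $Z(g)^*=Z(g^{-1})$, these operators generate a commutative unital $C^*$-algebra.

The vector $v'\in QV$ defines a probability measure $\eta$ on the spectrum of this algebra. For each point $\omega$ of the spectrum, $\tau_\omega(g)\coloneqq\omega(Z(g))$ is a positive definite function with $\tau_\omega(e)=1$. By dominated convergence and the assumption on $\rho_0$,
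\[
\int\lim_j\bbe_j\,\tau_\omega(g)\,d\eta(\omega)=\lim_j\bbe_j\langle\rho_0(g)v',v'\rangle=0.
\]
The integrand is nonnegative, so it vanishes almost everywhere. Lemma \ref{coefficient} now gives
\begin{equation}\label{Zbound}
\lim_j\bbe_j\|Z(g)v'\|^2=\int\lim_j\bbe_j|\tau_\omega(g)|^2\,d\eta(\omega)\le\frac1D.
\end{equation}

Let $P$ be the projection onto the fixed vectors of $\rho_0\rho_1$. Since $\rho_1$ commutes with $\sigma$, the unit vector $\rho_1(g)^{-1}v'$ lies in $QV$. Therefore
\[
|\langle v,v'\rangle|^2\le\|Pv'\|^2=\lim_j\bbe_j\langle\rho_0(g)v',\rho_1(g)^{-1}v'\rangle\le\limsup_j\bbe_j\|Z(g)v'\|\overset{\eqref{Zbound}}{\le}D^{-1/2}.\qedhere
\]
\end{proof}

\section{Main orthogonality lemma}\label{sec:angles}

Write $F=\bbf_5$, and let $M$ be the module of Section \ref{sec:codes} for $\Gamma$ and $p=5$. The three groups
\[
H_1\coloneqq M\rtimes\Gamma,\qquad H_2\coloneqq\langle u\rangle\cong\bbz/5,\qquad H_3\coloneqq\Gamma^F
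\]
have property (T). We place each pair of them in a larger group.
\begin{itemize}[leftmargin=*]
\item Let $L_{12}=(M\oplus M)\rtimes(\Gamma\times H_2)$, where $\Gamma$ acts diagonally and $u$ acts by $(m,m')\mapsto(m,m+m')$. We identify $H_1$ with $(M\oplus0)\rtimes\Gamma$.
\item Let $L_{23}=\Gamma^{F\times F}\rtimes H_2$, where $u$ permutes the coordinates by $(y,z)\mapsto(y,z+y)$. We identify $H_3$ with the group of functions $F\times F\to\Gamma$ that depend only on $z$.
\item Let $L_{13}$ be the subgroup of $(M\rtimes\Gamma)^F$ generated by the diagonal copy of $H_1$ and by $H_3=\Gamma^F$.
\end{itemize}

In each case $L_{ij}$ is generated by $H_i$ and $H_j$. This is clear for $L_{12}$ and $L_{13}$. For $L_{23}$, note that $u^aH_3u^{-a}$ consists of the functions that are constant on every line of slope $a$ in $F\times F$. Given a point $q\in F\times F$, take the function equal to $g$ on the line of slope $0$ through $q$ and the function equal to $h$ on the line of slope $1$ through $q$, both trivial elsewhere. Their commutator equals $[g,h]$ at $q$ and is trivial elsewhere. Since $\Gamma$ is perfect, we obtain the whole factor $\Gamma_q$.

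\begin{lemma}[main orthogonality lemma]\label{orthogonality}
For $1\le i<j\le3$, the subgroups $H_i$ and $H_j$ of $L_{ij}$ are $\varepsilon$-orthogonal with $\varepsilon=\sqrt6/5<\frac12$.
\end{lemma}
\begin{proof}
In each case, let $V$ be a representation of $L_{ij}$ with no nonzero fixed vector. We write $P=\frac15\sum_{a\in F}u^a$ for the projection onto $V^{H_2}$.

\medskip
\noindent\underline{The pair $H_1,H_2$}:
Write $V=V_0\oplus V_1$, where $V_0$ is the space fixed by the normal subgroup $M\oplus M$. Let $v=v_0+v_1$ be fixed by $H_1$. The vector $Pv_0$ is fixed by all of $L_{12}$, so it is zero.

The vector $u^av_1$ is fixed by $M_a\coloneqq\{(m,am):m\in M\}$. For $a\ne b$ we have $M_a+M_b=M\oplus M$. The projections onto $V^{M_a}$ and $V^{M_b}$ commute, so their product is the projection onto $V_0$. Hence the five vectors $u^av_1$ are pairwise orthogonal, and
\[
\|Pv\|^2=\tfrac15\|v_1\|^2\le\tfrac15\|v\|^2.
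\]

\medskip
\noindent\underline{The pair $H_2,H_3$}:
Write $V=V_0\oplus V_1$, where $V_0$ is now the space fixed by $\Gamma^{F\times F}$. Let $v=v_0+v_1$ be fixed by $H_3$. Again $Pv_0=0$.

For $q\in F\times F$, let $\Pi_q$ be the projection onto $V^{\Gamma_q}$. These projections commute with each other and with $\Gamma^{F\times F}$, and their product vanishes on $V_1$. Order the points of $F\times F$, and let $W_q$ be the range of $(1-\Pi_q)\prod_{q'<q}\Pi_{q'}$. Then $V_1$ is the orthogonal sum of the spaces $W_q$. Each $W_q$ is invariant under $\Gamma^{F\times F}$ and contains no nonzero vector fixed by $\Gamma_q$.

Fix $a\ne b$ in $F$ and a point $q$. On $W_q$, let $\rho_0$ be the action of $\Gamma_q$. Let $\rho_1$ be the action of the copy of $\Gamma$ embedded diagonally at the other four points of the line of slope $a$ through $q$. Define $\rho_2$ in the same way using the slope $b$. These three copies of $\Gamma$ have disjoint supports, so they commute. The $W_q$-component of $u^av_1$ is fixed by $\rho_0\rho_1$, and that of $u^bv_1$ is fixed by $\rho_0\rho_2$. Applying Proposition \ref{monogamy} on each $W_q$ and then the Cauchy--Schwarz inequality, we get
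\[
|\langle u^av_1,u^bv_1\rangle|\le D^{-1/4}\|v_1\|^2\le\tfrac1{20}\|v_1\|^2.
\]
There are $20$ ordered pairs $a\ne b$, so
\[
\|Pv\|^2\le\tfrac1{25}\big(5+20\cdot\tfrac1{20}\big)\|v_1\|^2\le\tfrac6{25}\|v\|^2.
\]

\medskip
\noindent\underline{The pair $H_1,H_3$}:
Let $\Delta\subset M^F$ be the diagonal, and let $N$ be the $\Gamma^F$-submodule that it generates. Then $L_{13}=N\rtimes\Gamma^F$. Let $v$ be a unit vector fixed by $H_3$, and let $\nu$ be its spectral measure on $\widehat N$. By subsection \ref{sec:spectral}, $\nu$ is $\Gamma^F$-invariant and $\nu(\{0\})=0$. Since $V^{H_1}\subset V^\Delta$ and $5/D\le6/25$, it suffices to prove that the annihilator $\Delta^\perp\subset\widehat N$ satisfies
\begin{equation}\label{annihilator}
\nu(\Delta^\perp)\le5/D.
\end{equation}

For $z\in F$, let $Y_z$ be the set of $\chi\in\Delta^\perp$ that are not fixed by the factor $\Gamma_z$. An element of $\Delta^\perp$ that is fixed by all five factors vanishes on $N$. So the sets $Y_z$ cover $\Delta^\perp\setminus\{0\}$.

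We claim that each $\Gamma_z$-orbit meets $Y_z$ at most once. Suppose that $\gamma\in\Gamma_z$ and that $\chi,\gamma\chi\in\Delta^\perp$. For $m\in N$ we have
\[
(\gamma\chi-\chi)(m)=\chi(\gamma^{-1}m-m),
\]
and $\gamma^{-1}m-m$ depends only on the $z$-th coordinate of $m$. We may therefore replace $m$ by the element of $\Delta$ with the same $z$-th coordinate, on which the left side vanishes. Thus $\gamma\chi=\chi$, which proves the claim.

Enumerate $\Gamma_z$ as $\gamma_1,\gamma_2,\dots$, and put
\[
A_j\coloneqq\{\chi\in Y_z:\gamma_j\chi\ne\gamma_i\chi\text{ for all }i<j\}.
\]
By the claim, the Borel sets $\gamma_jA_j$ are disjoint. For $\chi\in Y_z$, the sum $\sum_j1_{A_j}(\chi)$ is the size of the orbit of $\chi$, which is at least $D$ by Lemma \ref{quasirandom}. Hence
\[
D\,\nu(Y_z)\le\sum_j\nu(A_j)=\sum_j\nu(\gamma_jA_j)\le1.
\]
Summing over $z$ gives \eqref{annihilator}.
\end{proof}

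\section{Construction of the group}\label{sec:construction}

For $r\ge1$, let $\Omega_r\coloneqq X_r\times F\times F$, a set with $n_r$ points. We call the sets $X_r\times\{(y,z)\}$ its \emph{slices}. For each $\varphi\in\Hom_\Gamma(M,F^{X_r})$, define an action $\alpha_\varphi$ of the free product $H_1*H_2*H_3$ on $\Omega_r$ by
\begin{equation}\label{action}
\begin{aligned}
\gamma\cdot(x,y,z)&=(\gamma x,\,y,\,z),&&\gamma\in\Gamma\le H_1,\\
m\cdot(x,y,z)&=(x,\,y+\varphi(m)(x),\,z),&&m\in M\le H_1,\\
u\cdot(x,y,z)&=(x,\,y,\,z+y),\\
(\gamma_a)_{a\in F}\cdot(x,y,z)&=(\gamma_zx,\,y,\,z),&&(\gamma_a)_{a\in F}\in H_3.
\end{aligned}
\end{equation}
The first two lines define an action of $H_1$ because $\varphi$ is equivariant. Let $G$ be the quotient of $H_1*H_2*H_3$ by the intersection of the kernels of all these actions, over all $r$ and all $\varphi$.

\begin{proposition}\label{GhasT}
The group $G$ has property (T).
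\end{proposition}
\begin{proof}
For every $\varphi$, the actions of $H_i$ and $H_j$ in \eqref{action} extend to an action of $L_{ij}$, as follows.
\begin{itemize}[leftmargin=*]
\item In $L_{12}$, the element $(m,m')$ sends $(x,y,z)$ to $(x,\,y+\varphi(m)(x),\,z+\varphi(m')(x))$.
\item In $L_{23}$, the element $(\gamma_q)_{q\in F\times F}$ sends $(x,y,z)$ to $(\gamma_{(y,z)}x,\,y,\,z)$.
\item For $L_{13}$, the $z$-th factor of $(M\rtimes\Gamma)^F$ acts on $X_r\times F\times\{z\}$ by the first two lines of \eqref{action}, and fixes all other points.
\end{itemize}
So the homomorphism $H_i*H_j\to G$ factors through $L_{ij}$. By Lemma \ref{orthogonality}, the images of $H_1,H_2,H_3$ in $G$ are pairwise $\frac{\sqrt6}5$-orthogonal. They generate $G$ and have property (T), so Theorem \ref{criterion} applies.
\end{proof}

Call $\varphi$ \emph{nonconstant} if some function $\varphi(m)$, $m\in M$, is nonconstant on $X_r$.

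\begin{proposition}\label{alternating}
The actions $\alpha_\varphi$ of $G$ have the following properties.
\begin{enumerate}[leftmargin=*]
\item (alternating image) If $\varphi$ is nonconstant, then $\alpha_\varphi(G)=\Alt(\Omega_r)$.
\item (distinct kernels) If $\varphi,\varphi'\in\Hom_\Gamma(M,F^{X_r})$ are distinct and nonconstant, then $\ker\alpha_\varphi\ne\ker\alpha_{\varphi'}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The action of $L_{23}$ does not depend on $\varphi$. For every $q\in F\times F$, its subgroup $\Gamma_q$ acts $2$-transitively on the slice $X_r\times\{q\}$ and fixes all other points.

(1) Choose $m\in M$ and $x,x'\in X_r$ with $\varphi(m)(x)\ne\varphi(m)(x')$. Let $\sim$ be a $G$-invariant equivalence relation on $\Omega_r$ in which every class has at least two points. We claim that it has a single class.

First, each class is a union of slices. Indeed, a point of the slice over $q$ is equivalent to some other point. If the other point lies in the same slice, then the $2$-transitivity of $\Gamma_q$ puts the whole slice in one class. If it does not, then it is fixed by $\Gamma_q$, and the transitivity of $\Gamma_q$ on the slice gives the same conclusion.

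We may thus regard $\sim$ as a relation on $F\times F$. Applying $m$ to the equivalent points $(x,y,z)$ and $(x',y,z)$ gives
\[
(y+\varphi(m)(x),\,z)\sim(y+\varphi(m)(x'),\,z)\quad\text{for all }y,z.
\]
Since $F$ has prime order, it follows that $(y,z)\sim(y',z)$ for all $y,y',z$. Applying $u$ to $(0,z)\sim(1,z)$ gives $(0,z)\sim(1,z+1)$. This proves the claim.

The claim applies to the partition into orbits, so the action is transitive. The classes of any invariant equivalence relation then have equal size, and the claim shows that the action is primitive. Theorem \ref{marggraf}, applied to $\Gamma_q$ with $k=n_r/25$, gives $\alpha_\varphi(G)\ge\Alt(\Omega_r)$. Equality holds because $G$ is generated by perfect subgroups and elements of odd order.

(2) Suppose that the kernels agree. Then $\alpha_{\varphi'}$ is the composition of $\alpha_\varphi$ with an automorphism of $\Alt(\Omega_r)$. Since $n_r>6$, this automorphism is conjugation by some $\theta\in\Sym(\Omega_r)$. The permutation $\theta$ commutes with each $\Gamma_q$. It therefore preserves the set of points moved by $\Gamma_q$, which is the slice over $q$. By $2$-transitivity, the stabilizer in $\Gamma_q$ of a point of this slice fixes no other point of the slice. Hence $\theta$ is the identity. So $\alpha_\varphi=\alpha_{\varphi'}$, and the second line of \eqref{action} gives $\varphi=\varphi'$.
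\end{proof}

It remains to count.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $n_r$ be as in \eqref{nr}. Given $C>1$, choose $d$ so large that $5^{d/100}\ge C^{\ell^2}$, and let $G$ be the group constructed above. It is a Kazhdan group by Proposition \ref{GhasT}.

A homomorphism $\varphi$ that fails to be nonconstant is determined by the $d$ constants $\varphi(e_i)$. By \eqref{rate}, and since $|X_r|\ge4$, the number $K_r$ of nonconstant elements of $\Hom_\Gamma(M,F^{X_r})$ satisfies
\[
K_r\ge5^{d|X_r|/2}-5^d\ge5^{d|X_r|/4}=5^{dn_r/100}\ge C^{\ell^2n_r}\ge C^{n_{r+1}}.
\]
By Proposition \ref{alternating}, $G$ has $K_r$ distinct normal subgroups with quotient $\Alt(n_r)$. This quotient is nonabelian and simple, so $G$ maps onto $\Alt(n_r)^{K_r}$.

For each of these $K_r$ actions, choose a point stabilizer. These are maximal subgroups of index $n_r$, and they are distinct because their normal cores are distinct. Therefore
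\[
m_n(G)\ge K_r\ge C^n\quad\text{whenever } n_r\le n<n_{r+1}.
\]
Both conclusions pass to any group that maps onto $G$, so Theorem \ref{cover} lets us replace $G$ by a torsion-free hyperbolic Kazhdan group.
\end{proof}

\begin{remark}
Composing the maps $\alpha_\varphi$ with the $(n_r-1)$-dimensional irreducible representation of $\Alt(n_r)$ shows that, for $n\ge n_1$, the group $G$ has at least $C^n$ inequivalent irreducible unitary representations of dimension at most $n$. The general upper bound for a Kazhdan group is $e^{O(n^2)}$ \cite{HRV}.
\end{remark}

\end{document}
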